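\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ptop}{P_{\rm top}}
\newcommand{\lmax}{\lambda^+_{\max}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\EFix}{EFix}
\DeclareMathOperator{\HFix}{HFix}
\DeclareMathOperator{\NFix}{NFix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}

\title{On the pressure of periodic orbits without uniform expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

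\begin{abstract}
Let $f$ be a $C^r$ map, $1<r\le\infty$, of a manifold of any dimension. For every $t>1/(r-1)$ we bound the growth of all periodic points, weighted by $\lvert\det(I-df^n)\rvert^t$, in terms of entropy and Lyapunov exponents. The threshold $1/(r-1)$ is optimal. It follows that for $C^\infty$ maps the formula of Gelfert and Wolf for the topological pressure holds without any uniformity in the expansion of the periodic orbits. For finite $r$ we bound the error, with the optimal coefficient. We also show that $C^\infty$ maps are asymptotically periodic-expansive in every dimension, which answers a question of Burguet. Further consequences are equidistribution and large deviation results for periodic orbits, and the sharp bound for the entropy of symbolic extensions of $C^r$ maps.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The periodic orbits of a uniformly hyperbolic system determine its topological pressure and its equilibrium states, a principle which goes back to Bowen~\cite{Bow}. Without uniform hyperbolicity only half of this survives. Katok's closing argument~\cite{Kat} still produces enough periodic orbits near a hyperbolic measure. There may, however, be far too many of them, since their number can grow superexponentially~\cite{Kal}. One therefore has to decide which orbits to count.

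Gelfert and Wolf~\cite[Theorem~1]{GW} considered a $C^{1+\varepsilon}$ map on a locally maximal set, and potentials $\varphi$ whose pressure is approached by ergodic measures with all Lyapunov exponents larger than some $\alpha>0$. Under an additional positive entropy condition they proved that
\begin{equation}\label{GW}
\Ptop(\varphi)=\lim_{\ell\to\infty}\limsup_{n\to\infty}\frac1n\log\sum_{x\in\EFix(f^n,\alpha,\ell)}\exp S_n\varphi(x).
\end{equation}
The sum runs over the periodic orbits along which $\lVert(df^k)^{-1}\rVert\le\ell e^{-k\alpha}$ for all $k$. An earlier result of this type for surfaces is in~\cite{CH}. For fixed $\ell$ these orbits lie in a uniformly expanding set, so they are separated and the upper bound is automatic. Formula~\eqref{GW} says nothing about orbits whose constant $\ell$ grows with the period.

Burguet~\cite{Bu20} removed the parameter $\ell$ for $C^\infty$ interval maps and $C^\infty$ surface diffeomorphisms. He showed that small dynamical balls contain few periodic points with exponents bounded away from zero, and he asked whether this \emph{asymptotic periodic expansiveness} persists in dimension three and higher. For $C^r$ interval maps he bounded the local growth rate by the sharp value $R(f)/(r-1)$, where $R(f)=\lim\frac1n\log^+\sup\lVert df^n\rVert$. For $C^r$ surface diffeomorphisms he obtained $\frac{2(3r-1)}{r(r-1)}\max\{R(f),R(f^{-1})\}$, which he did not expect to be sharp. Liao and Tong~\cite{LT} have since found precise asymptotics for $C^\infty$ surface diffeomorphisms. To our knowledge the higher-dimensional question has remained open. Here we treat every dimension and every $r>1$, and we allow arbitrary critical sets.

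\subsection{Statement of the results}
Let $f$ be a $C^r$ map, $1<r\le\infty$, of a $d$-dimensional manifold, let $\Lambda$ be a compact invariant set, and let $\varphi\colon\Lambda\to\bR$ be continuous. Write $\lambda^+(\mu)$ for the sum of the positive Lyapunov exponents of an invariant measure $\mu$, and $\lmax$ for its supremum. Our basic inequality (Theorem~\ref{upper}) needs no hyperbolicity. For every $t>1/(r-1)$,
\begin{multline}\label{intro1}
\limsup_{n\to\infty}\frac1n\log\sum_{x\in\Fix(f^n)}\lvert\det(I-df^n(x))\rvert^t\exp S_n\varphi(x)\\
\le\sup_\mu\Big(h_\mu(f)+\int\varphi\,d\mu+t\lambda^+(\mu)\Big).
\end{multline}
It fails in general for every $0\le t<1/(r-1)$, in every dimension.

Now let $\Lambda$ be locally maximal, and let the pressure of $\varphi$ be approached by ergodic measures with all exponents larger than $\alpha>0$. Denote by $\EFix(f^n,\alpha)$ the set of \emph{all} fixed points of $f^n$ whose exponents are at least $\alpha$. We prove (Theorem~\ref{main}) that
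\begin{equation}\label{intro2}
\Ptop(\varphi)\le\limsup_{n\to\infty}\frac1n\log\sum_{x\in\EFix(f^n,\alpha)}\exp S_n\varphi(x)\le\Ptop(\varphi)+\frac{\lmax-d\alpha}{r-1}.
\end{equation}
Thus for $C^\infty$ maps the parameter $\ell$ can be deleted from~\eqref{GW}. One may then even sum over all periodic points with $\lvert\det(I-df^n(x))\rvert\ge e^{-\gamma n}$, for any fixed $\gamma>0$. For finite $r$ the parameter cannot be deleted, and the coefficient $1/(r-1)$ is optimal. Theorem~\ref{main} also gives an exact formula for every $r>1$, in which the orbits omitted from~\eqref{GW} are counted with a weight.

In Corollary~\ref{localgrowth} we bound the local growth rate of periodic points with exponents away from zero by $\lmax/(r-1)\le dR(f)/(r-1)$. This answers Burguet's question and improves his bound for surfaces. For $C^\infty$ maps we deduce that periodic orbits equidistribute to a unique expanding equilibrium state, with exponentially small deviations (Theorem~\ref{equi}). Applied to nonperiodic orbits, the same estimate gives a symbolic extension with entropy function $h+\lambda^+/(r-1)$ (Theorem~\ref{sex}).

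We view an orbit as a solution of the system $x_{i+1}=f(x_i)$. As in the work of Artin and Mazur~\cite{AM} and of Yomdin~\cite{Y85,Y87}, we replace $f$ by polynomials and use B\'ezout's theorem. Our induction, however, runs over the scale and not over time. At scale $\rho$ the solutions can spread only in as many directions as the linearized system has singular values below roughly $\rho^{r-1}$. Summing over the scales produces a determinant to the power $1/(r-1)$.

Section~\ref{s2} fixes the notation and introduces the linearized system. Section~\ref{s3} contains the counting argument. In Section~\ref{s4} we prove the pressure formulas and show that they are sharp. Section~\ref{s5} deals with equidistribution and large deviations, and Section~\ref{s6} with symbolic extensions.

\section{Preliminaries from smooth ergodic theory}\label{s2}

Let $M$ be a smooth Riemannian manifold of dimension $d$, and let $f\colon M\to M$ be of class $C^r$ with $1<r\le\infty$. For finite $r$ this means that the derivative of order $q=\lceil r\rceil-1$ is locally $(r-q)$-H\"older. For $r=\infty$ we read $1/(r-1)$ as $0$. Put $\beta_0=\min\{1,r-1\}$.

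Let $\Lambda\subset M$ be compact with $f(\Lambda)\subset\Lambda$. When we assume that $\Lambda$ is \emph{locally maximal}, we only use that it contains every periodic orbit lying in some neighborhood $U$ of $\Lambda$. We write $S_n\varphi=\sum_{i<n}\varphi\circ f^i$ and $\dist_n(x,y)=\max_{0\le i<n}\dist(f^ix,f^iy)$, and $\diam_n$ for the diameter in this metric. A set is \emph{$(n,\delta)$-separated} if its points have mutual distances $\dist_n>\delta$.

Let $\cM$ be the space of invariant probability measures on $\Lambda$ with the weak$*$ topology, and let $\cM_{\rm E}$ be the set of ergodic ones. Let $-\infty\le\lambda_1(x)\le\dots\le\lambda_d(x)$ be the Lyapunov exponents at $x$. For $\mu\in\cM$ and $\varphi\in C(\Lambda,\bR)$ put
\[
\chi(\mu)=\int\lambda_1\,d\mu,\qquad \lambda^+(\mu)=\int\sum_i\max\{\lambda_i,0\}\,d\mu,\qquad P_\mu(\varphi)=h_\mu(f)+\int\varphi\,d\mu.
\]
The number $\lmax=\sup_{\cM}\lambda^+$ is finite, and $\Ptop(\varphi)=\sup_{\cM}P_\mu(\varphi)$ by the variational principle.

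For $x\in\Fix(f^n)=\{x\in\Lambda\colon f^nx=x\}$, let $\omega_x$ be the invariant probability on its orbit and let $\Delta_n(x)=\lvert\det(I-df^n(x))\rvert$. For $\alpha>0$, $\ell\in\bN$ and $\gamma\in\bR$ we consider the following subsets of $\Fix(f^n)$:
\begin{align*}
\EFix(f^n,\alpha,\ell)&=\{x\colon\lVert df^k(f^ix)^{-1}\rVert\le\ell e^{-k\alpha}\text{ for all }i,k\ge0\},\\
\EFix(f^n,\alpha)&=\{x\colon\lambda_1(x)\ge\alpha\},\\
\HFix(f^n,\alpha)&=\{x\colon\lvert\lambda_i(x)\rvert\ge\alpha\text{ for all }i\},\\
\NFix(f^n,\gamma)&=\{x\colon\Delta_n(x)\ge e^{-\gamma n}\}.
\end{align*}
By $\EFix(f^n,0)$ we mean the set of all $x\in\Fix(f^n)$ with $\lambda_1(x)>0$. Writing $\Delta_n$ as a product over the eigenvalues gives
\begin{equation}\label{hypdet}
\Delta_n(x)\ge(1-e^{-\alpha})^d\,e^{n\lambda^+(\omega_x)}\qquad\text{for }x\in\HFix(f^n,\alpha).
\end{equation}
Hence, for $\gamma>0$ and large $n$, each of the four sets is contained in the next.

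We will use the following standard form of Misiurewicz's argument.

\begin{lemma}\label{mis}
Let $\mu\in\cM$ and $\rho,\eta>0$. There is a neighborhood $\cU$ of $\mu$ such that, for large $n$, the set $\{x\in\Fix(f^n)\colon\omega_x\in\cU\}$ is a union of at most $e^{n(h_\mu(f)+\eta)}$ sets with $\diam_n\le\rho$.
\end{lemma}

\begin{proof}
Otherwise, using convex neighborhoods shrinking to $\mu$, we find $n_k\to\infty$ and $(n_k,\rho/2)$-separated sets $E_k\subset\Fix(f^{n_k})$ with more than $e^{n_k(h_\mu(f)+\eta)}$ points, such that the average of $\omega_x$ over $E_k$ tends to $\mu$. The proof of the variational principle~\cite[Theorem~8.6]{Wal} gives $h_\mu(f)\ge\limsup\frac1{n_k}\log\card E_k$. This is impossible, since $h_\mu(f)$ is finite.
\end{proof}

Let $H$ be a linear map between Euclidean spaces and let $\sigma>0$. Denote by $\kappa(H,\sigma)$ the number of eigenvalues of $H^*H$ which are smaller than $\sigma^2$. This is the largest dimension of a subspace on which $\lvert Hv\rvert<\sigma\lvert v\rvert$ for $v\ne0$. It follows that:
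\begin{itemize}
\item $\kappa$ is additive under orthogonal direct sums;
\item deleting $j$ rows of $H$ increases $\kappa$ by at most $j$;
\item $\kappa(H',\sigma)\le\kappa(H,2\sigma)$ whenever $\lVert H-H'\rVert\le\sigma$.
\end{itemize}
By the \emph{singular values} $s_i$ of $H$ we mean the square roots of the eigenvalues of $HH^*$. Put
\[
w_\sigma(H)=\prod_i\min\{1,s_i/\sigma\},\qquad J_\sigma(H)=\det(HH^*+\sigma^2I)^{1/2},
\]
where $J_\sigma$ is also defined for $\sigma=0$. Since $s=\min\{1,s/\sigma\}\max\{s,\sigma\}$, we have
\begin{equation}\label{wJ}
J_0(H)\le w_\sigma(H)J_\sigma(H).
\end{equation}

Given $x\in\Lambda$, define on the orthogonal sum $\bigoplus_{i=0}^{n-1}T_{f^ix}M$ the operator
\[
R_{x,n}v=\big(v_i-df(f^{i-1}x)v_{i-1}\big)_{1\le i\le n-1}.
\]
It is onto and has a $d$-dimensional kernel. For $x\in\Fix(f^n)$, let $L_{x,n}$ be the square operator obtained by adding the zeroth component $v_0-df(f^{n-1}x)v_{n-1}$. Such operators go back to Mather~\cite{Mat}. Row operations of determinant one turn the $i$th component of $R_{x,n}v$ into $v_i-df^i(x)v_0$. Together with the identity $\det(I+BB^*)=\det(I+B^*B)$, this gives
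\begin{equation}\label{dets}
J_0(L_{x,n})=\Delta_n(x),\qquad J_0(R_{x,n})^2=\det\sum_{i=0}^{n-1}df^i(x)^*df^i(x)\ge1.
\end{equation}
If $x\in\EFix(f^n,\alpha,\ell)$, then $L_{x,n}=I-B$ with $\lVert B^{-k}\rVert\le\ell e^{-k\alpha}$. Hence $L_{x,n}^{-1}=-\sum_{k\ge1}B^{-k}$ has norm at most $\ell/(e^\alpha-1)$, and
\begin{equation}\label{wone}
w_\sigma(L_{x,n})=1\qquad\text{for }x\in\EFix(f^n,\alpha,\ell)\text{ and }\sigma\le(e^\alpha-1)/\ell.
\end{equation}

The next lemma is a one-sided analogue of the Thouless formula of spectral theory (compare~\cite{CS}).

\begin{lemma}\label{thouless}
Let $\mu\in\cM$ and $\eta>0$. There are $\sigma,C>0$ and $\psi\in C(\Lambda,\bR)$ with $\int\psi\,d\mu<\lambda^+(\mu)+\eta$ such that, for all $n$,
\[
\log J_\sigma(H)\le S_n\psi(x)+C
\]
whenever $H=R_{x,n}$ with $x\in\Lambda$, or $H=L_{x,n}$ with $x\in\Fix(f^n)$.
\end{lemma}

\begin{proof}
The functions $\psi_{N,\sigma}(x)=\frac1N\log J_\sigma(R_{x,N+1})$ are continuous and nonnegative. Choose an orthonormal basis $(e_j)$ of $T_xM$ adapted to the Lyapunov filtration. By~\eqref{dets} and Hadamard's inequality,
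\[
J_0(R_{x,N+1})^2\le\prod_j\sum_{i=0}^N\lvert df^i(x)e_j\rvert^2 .
\]
So the functions $\psi_{N,0}$ are uniformly bounded, and $\limsup_N\psi_{N,0}\le\sum_j\max\{\lambda_j,0\}$ almost everywhere. By Fatou's lemma we can fix $N$, and then a small $\sigma$, such that $\psi=\psi_{N,\sigma}$ satisfies $\int\psi\,d\mu<\lambda^+(\mu)+\eta$.

Let $0\le j<N$. Group the block rows $j+1,j+2,\dots,n-1$ of $H$ into runs of length $N$. At most $2N$ block rows of $H$ are left over. The diagonal block of $HH^*$ belonging to the run $i+1,\dots,i+N$ is $R_{f^ix,N+1}R_{f^ix,N+1}^*$. By Fischer's inequality, the determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. Since $\psi\ge0$, we get
\[
\log J_\sigma(H)\le N\sum_{0\le i<n,\ i\equiv j\ (\mathrm{mod}\ N)}\psi(f^ix)+C,
\]
where $C$ accounts for the rows left over. Now average over $j$.
\end{proof}

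\section{Counting orbits in a dynamical ball}\label{s3}

Throughout this section $r$ is finite and $q=\lceil r\rceil-1$.

\subsection{Polynomial maps}
We begin with a covering estimate in the spirit of Yomdin's quantitative transversality~\cite{Y85}. We need to know how the constant depends on the dimension, so we give a direct proof. The device of measuring a set by a polar curve is familiar in real algebraic geometry; see for example~\cite{DK}.

\begin{lemma}\label{poly}
There is $C_0=C_0(q)$ with the following property. Let $Q\colon\bR^N\to\bR^{N'}$, $0\le N'\le N$, be a polynomial map of degree at most $q$, let $0\le k\le N$, and let $0<\theta\le1$. Then
\[
S=\{y\in[-1,1]^N\colon\lvert Q(y)\rvert\le\theta,\ \kappa(dQ(y),1)\le k\}
\]
can be covered by $e^{C_0N^3}\theta^{-k}$ cubes of side $\theta$.
\end{lemma}

\begin{proof}
Let $y\in S$ and $H=dQ(y)$. Let $V$ be spanned by eigenvectors for the $k$ smallest eigenvalues of $H^*H$. The component of any vector $v$ orthogonal to $V$ has norm at most $\lvert Hv\rvert$. By the Cauchy--Binet formula there is a coordinate projection $\pi\colon\bR^N\to\bR^k$ with $\lvert\det(\pi|V)\rvert\ge2^{-N}$. As $\lVert\pi\rVert\le1$, this gives $\lvert\pi v\rvert\ge2^{-N}\lvert v\rvert$ on $V$. Therefore
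\[
\lvert v\rvert\le(1+2^N)\lvert Hv\rvert+2^N\lvert\pi v\rvert\qquad\text{for all }v\in\bR^N.
\]
Choose $c\in\theta\bZ^k\cap[-1,1]^k$ whose coordinates are within $\theta$ of those of $\pi y$. Put $F=2^{N+2}(Q,\pi-c)$ and $\tau=2^{2N+2}\theta$. Then $y$ belongs to the bounded open set
\[
\Omega=\{z\in\bR^N\colon\lvert z\rvert^2<2N,\ \lvert F(z)\rvert<\tau,\ \lvert dF(z)v\rvert>\lvert v\rvert\text{ for all }v\ne0\}.
\]
There are at most $2^N(3/\theta)^k$ pairs $(\pi,c)$. So it suffices to cover each $\Omega$ by $e^{O(N^3)}$ cubes of side $\theta$.

The polynomial
\[
W(z)=(2N-\lvert z\rvert^2)\,(\tau^2-\lvert F(z)\rvert^2)\det\big(dF(z)^*dF(z)-I\big)
\]
has degree at most $K=4qN$. It is positive on $\Omega$ and vanishes on $\partial\Omega$. Take finitely many components of $\Omega$. If $a$ is a small enough regular value of $\nabla W$, then $W(z)-a\cdot z$ has an interior maximum in each of them, and this maximum is a nondegenerate solution of $\nabla W=a$. By B\'ezout's theorem, $\Omega$ has at most $K^N$ components.

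Next we bound the length of the projection of $\Omega$ to the first axis. Write $z=(z_1,z')$ and let $Z\subset\Omega$ be compact. Choose a small regular value $a'$ of $\partial_{z'}W\colon\bR^N\to\bR^{N-1}$. Then $\Gamma=\{z\in\Omega\colon\partial_{z'}W(z)=a'\}$ is a smooth curve (for $N=1$ take $\Gamma=\Omega$). On every slice $\Omega\cap\{z_1=\text{const}\}$ which meets $Z$, the function $W-a'\cdot z'$ has an interior maximum. So the projection of $\Gamma$ contains that of $Z$.

The map $F$ has at most $2N$ components $F_i$. For almost every $u$, the points of $\Gamma\cap\{F_i=u\}$ are nondegenerate solutions of $N$ polynomial equations, so there are at most $qK^{N-1}$ of them. Since $dF$ expands every vector on $\Omega$,
\[
\operatorname{length}\Gamma\le\sum_i\int_\Gamma\lvert dF_i\rvert=\sum_i\int_{-\tau}^{\tau}\card\big(\Gamma\cap\{F_i=u\}\big)\,du\le\tau K^N.
\]
Thus the projection of $\Omega$ consists of at most $K^N$ intervals, of total length at most $\tau K^N$. It is covered by $K^N(1+2^{2N+2})$ intervals of length $\theta$. The same holds for the other axes, and we take the product of these covers.
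\end{proof}

\subsection{From one scale to the next}
We first record a crude estimate for iterates.

\begin{lemma}\label{charts}
There is $A\ge2$ such that $f|\Lambda$ is $A$-Lipschitz and the following holds for all $z\in\Lambda$ and $p\in\bN$. The map $\exp_z$ is $2$-bi-Lipschitz on the ball of radius $1/A$. The map $g=\exp_{f^pz}^{-1}\circ f^p\circ\exp_z$ is defined for $\lvert u\rvert\le A^{-p}$, and there its Taylor polynomial $\bar g$ of degree $q$ at $0$ satisfies
\[
\lvert g(u)-\bar g(u)\rvert\le A^p\lvert u\rvert^r,\qquad\lVert dg(u)-d\bar g(u)\rVert\le A^p\lvert u\rvert^{r-1}.
\]
\end{lemma}

\begin{proof}
For a map $h$ on the unit ball with $h(0)=0$, let $\lVert h\rVert_r$ be the maximum of the norms of its derivatives of orders $1,\dots,q$ and of the H\"older constant of $d^qh$. The chain rule gives $\lVert h'\circ h\rVert_r\le C\lVert h'\rVert_r$ whenever $\lVert h\rVert_r\le1$.

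The maps $f_y=\exp_{fy}^{-1}\circ f\circ\exp_y$, $y\in\Lambda$, are uniformly $C^r$ near $0$. For small $a>0$ put $\tau_i=a^{p+1-i}$ and $h_i(u)=\tau_{i+1}^{-1}f_{f^iz}(\tau_iu)$, $0\le i<p$. Then $\lVert h_i\rVert_r=O(a)$, uniformly in $z$, $p$ and $i$. If $a$ is small enough, induction shows that the composition $u\mapsto a^{-1}g(a^{p+1}u)$ of the $h_i$ has $\lVert\cdot\rVert_r\le1$. By Taylor's formula, every large $A\ge a^{-2r}$ works.
\end{proof}

We treat two cases together. In the \emph{periodic case}, $E\subset\Fix(f^n)$ and $H_x=L_{x,n}$. In the \emph{open case}, $E\subset\Lambda$ and $H_x=R_{x,n}$. The open case is used only in Section~\ref{s6}.

\begin{lemma}\label{step}
Let $0<\varepsilon<\min\{\frac13,\frac{r-1}2\}$ and $\beta=r-1-2\varepsilon$. There are $C_1$ and $T_*$ such that the following holds in both cases, for all $T\ge T_*$, $n\ge1$ and $k\ge0$. If $\diam_nE\le e^{-T}$ and $\kappa(H_x,e^{-\beta T})\le k$ for all $x\in E$, then $E$ is a union of at most
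\[
\exp\big((\varepsilon+2\varepsilon^2)Tk+C_1(1+nT^{-1/3})\big)
\]
sets with $\diam_n\le e^{-(1+\varepsilon)T}$.
\end{lemma}

\begin{proof}
We take $T$ large, independently of $n$, $k$ and $E$, and put
\[
p=\Big\lfloor\frac{\varepsilon^2T}{\log A}\Big\rfloor,\quad m=\Big\lceil\frac np\Big\rceil,\quad b=\lceil T^{1/3}\rceil,\quad\sigma=\tfrac18e^{-\beta T},\quad\theta=e^{-(\varepsilon+2\varepsilon^2)T}.
\]
Let $n_i=ip$ for $0\le i<m$, and let $n_m=n$. Fix $z\in E$. To $x\in E$ we assign the vector $u(x)=(u_i(x))_{0\le i<m}$, where $u_i(x)=\exp_{f^{n_i}z}^{-1}(f^{n_i}x)$. Note that $\lvert u_i(x)\rvert\le e^{-T}\le A^{-p}$.

Let $g_i$ be the map of Lemma~\ref{charts} for the point $f^{n_i}z$ and the time $n_{i+1}-n_i$. Then $u(x)$ is a zero of
\[
G(u)=\big(u_{i+1}-g_i(u_i)\big)_i .
\]
Here $0\le i<m$ and $u_m=u_0$ in the periodic case, while $0\le i<m-1$ in the open case. Let $Q$ be obtained from $G$ by replacing each $g_i$ with $\bar g_i$. At the point $u(x)$, Lemma~\ref{charts} gives
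\begin{equation}\label{taylor}
\lvert Q_i\rvert\le e^{(\varepsilon^2-r)T}\ \text{ for all }i,\qquad\lVert dQ-dG\rVert\le e^{(\varepsilon^2-r+1)T}\le\sigma.
\end{equation}

We compare $dG=dG(u(x))$ with $H_x$. Given $v=(v_i)_{i<m}$, transport $v_i$ to $T_{f^{n_i}x}M$ by the derivative of the exponential map, and push it forward by $df$ to the times strictly between $n_i$ and $n_{i+1}$. This defines a linear map $v\mapsto\tilde v$ with $\lvert\tilde v\rvert\ge\lvert v\rvert/2$. The only nonzero components of $H_x\tilde v$ are the transported components of $dG\,v$, so $\lvert H_x\tilde v\rvert\le2\lvert dG\,v\rvert$. Hence, at $u(x)$,
\begin{equation}\label{kappa}
\kappa(dQ,\sigma)\le\kappa(dG,2\sigma)\le\kappa(H_x,8\sigma)\le k.
\end{equation}

The dimension $md$ may be too large for Lemma~\ref{poly}, so we cut the system into pieces. Divide $\{0,\dots,m-1\}$ into $\lceil m/b\rceil$ intervals $B$, each with $\lvert B\rvert\le b$ elements. Delete the components $Q_i$ which involve two different intervals, and let $c$ be their number. Then $c=0$ if $m\le b$, and $c\le2m/b$ in general. What remains is a direct sum of polynomial maps $Q_B$ in the variables $u_B=(u_i)_{i\in B}$. Put $k_B=\kappa(dQ_B(u_B(x)),\sigma)$. By~\eqref{taylor}, \eqref{kappa} and $\varepsilon<1/3$,
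\[
\sum_Bk_B\le k+cd,\qquad\lvert Q_B(u_B(x))\rvert\le\sqrt b\,e^{(\varepsilon^2-r)T}\le\sigma\theta e^{-T}.
\]

Sort the points of $E$ according to the sequence $(k_B)$. For each sequence and each $B$, apply Lemma~\ref{poly} to the map $y\mapsto\sigma^{-1}e^TQ_B(e^{-T}y)$ with $N=d\lvert B\rvert$. This divides $E$ into at most
\[
\theta^{-k-cd}\prod_B(d\lvert B\rvert+1)\,e^{C_0(d\lvert B\rvert)^3}
\]
sets, on each of which $u(x)$ stays in a cube of side $\theta e^{-T}$. Each such set satisfies
\[
\diam_n\le2\sqrt d\,A^p\theta e^{-T}\le e^{-(1+\varepsilon)T}.
\]
If $m=1$, the number of sets is at most a constant times $\theta^{-k}$. If $m\ge2$, then $m\le2n/p=O(n/T)$. In that case both $\sum_B\lvert B\rvert^3\le mb^2$ and $c\log(1/\theta)\le2mT/b$ are $O(nT^{-1/3})$.
\end{proof}

\subsection{Summing over the scales}
The following estimate is the source of all our upper bounds.

\begin{proposition}\label{local}
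Let $t>1/(r-1)$ and $\sigma,\eta>0$. There is $\rho>0$ with the following properties.
\begin{itemize}
\item[(a)] There is $C$ such that, for all $n$ and all $E\subset\Fix(f^n)$ with $\diam_nE\le\rho$,
\[
\sum_{x\in E}w_\sigma(L_{x,n})^t\le Ce^{\eta n}.
\]
\item[(b)] For each $\delta>0$ there is $C_\delta$ such that, for all $n$ and all $(n,\delta)$-separated sets $E\subset\Lambda$ with $\diam_nE\le\rho$,
\[
\sum_{x\in E}w_\sigma(R_{x,n})^t\le C_\delta e^{\eta n}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\varepsilon$ in Lemma~\ref{step} so small that $t_1=(1+\varepsilon)(1+3\varepsilon)/\beta<t$, and fix $t_2\in(t_1,t)$. Let $T_j=(1+\varepsilon)^jT_0$, where $T_0\ge T_*$ is so large that
\[
e^{-\varepsilon^2T_0}\le\tfrac12,\qquad C_1\sum_{j\ge0}T_j^{-1/3}\le\eta,\qquad e^{-(t-t_2)\beta T_0}\le\sigma^t.
\]
Put $\rho=e^{-T_0}$ and $k_j(x)=\kappa(H_x,e^{-\beta T_j})$. Let $\Pi(x)\le1$ be the product of the singular values of $H_x$ which are smaller than $e^{-\beta T_0}$. The last condition on $T_0$ gives
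\begin{equation}\label{wPi}
w_\sigma(H_x)^t\le\Pi(x)^{t_2}.
\end{equation}

We claim that if $0\le i\le J$ and $E$ is $(n,e^{-T_J})$-separated with $\diam_nE\le e^{-T_i}$, then
\begin{equation}\label{kraft}
\sum_{x\in E}\exp\Big(-(\varepsilon+3\varepsilon^2)\sum_{j=i}^{J-1}T_jk_j(x)\Big)\le\prod_{j=i}^{J-1}2\exp\big(C_1(1+nT_j^{-1/3})\big).
\end{equation}
For $i=J$ the set $E$ has at most one point. To pass from $i+1$ to $i$, split $E$ according to the value $k$ of $k_i(x)$, and apply Lemma~\ref{step} with $T=T_i$ to each part. Then use the claim for $i+1$ on each resulting set. Since $\sum_{k\ge0}e^{-\varepsilon^2T_ik}\le2$, this proves~\eqref{kraft}.

A singular value $s>0$ is counted by $k_j$ exactly when $\beta T_j<\log(1/s)$. The sum of $\varepsilon T_j=T_{j+1}-T_j$ over these $j$, if there are any, is at most $(1+\varepsilon)\beta^{-1}\log(1/s)$. In the periodic case, \eqref{kraft} with $i=0$ therefore gives
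\begin{equation}\label{kraft2}
\sum_{x\in E}\Pi(x)^{t_1}\le C_2^Je^{\eta n},\qquad C_2=2e^{C_1},
\end{equation}
for every $(n,e^{-T_J})$-separated set $E$ with $\diam_nE\le\rho$. In the open case each $k_j$ also counts the $d$-dimensional kernel. This multiplies the right side of~\eqref{kraft2} by a factor which depends on $J$ but not on $n$. Taking $e^{-T_J}\le\delta$ and using~\eqref{wPi}, we obtain (b).

To prove (a), let $s(x)$ be the smallest singular value of $L_{x,n}$. Points with $s(x)=0$ contribute nothing. Suppose that $y\ne x$ lies in $\Fix(f^n)$ and that $\dist_n(x,y)\le1/A$. The vector with components $v_i=\exp_{f^ix}^{-1}(f^iy)$ satisfies $\lvert(L_{x,n}v)_i\rvert\le C_3\lvert v_{i-1}\rvert^{1+\beta_0}$, with indices taken modulo $n$. Hence
\begin{equation}\label{sep}
s(x)\le C_3\dist_n(x,y)^{\beta_0}.
\end{equation}
As $s(x)$ is uniformly bounded, this holds for all $y\ne x$ in $\Fix(f^n)$ after enlarging $C_3$.

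Let $E_j$ be the set of $x\in E$ for which $j$ is the least index with $s(x)\ge e^{-\beta T_j}$. By~\eqref{sep} there is $j_0$, independent of $j$, $n$ and $E$, such that $E_j$ is $(n,e^{-T_{j+j_0}})$-separated. For $j\ge1$ we have $\Pi(x)\le s(x)<e^{-\beta T_{j-1}}$ on $E_j$. So \eqref{wPi} and \eqref{kraft2} give
\[
\sum_{x\in E}w_\sigma(L_{x,n})^t\le C_2^{j_0}\Big(1+\sum_{j\ge1}C_2^je^{-(t_2-t_1)\beta T_{j-1}}\Big)e^{\eta n}.
\]
The series converges because $T_j$ grows geometrically.
\end{proof}

\section{Topological pressure and periodic points}\label{s4}

\subsection{Upper bounds}
We return to the range $1<r\le\infty$.

\begin{theorem}\label{upper}
Let $f\colon M\to M$ be a $C^r$ map, let $\Lambda$ be a compact invariant set, and let $\varphi\in C(\Lambda,\bR)$. For every $t>1/(r-1)$, every $\sigma>0$ and every closed set $\cK\subset\cM$,
\begin{align}
\limsup_{n\to\infty}\frac1n\log\sum_{\substack{x\in\Fix(f^n)\\ \omega_x\in\cK}}w_\sigma(L_{x,n})^te^{S_n\varphi(x)}&\le\sup_{\mu\in\cK}P_\mu(\varphi),\label{up1}\\
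\limsup_{n\to\infty}\frac1n\log\sum_{\substack{x\in\Fix(f^n)\\ \omega_x\in\cK}}\Delta_n(x)^te^{S_n\varphi(x)}&\le\sup_{\mu\in\cK}\big(P_\mu(\varphi)+t\lambda^+(\mu)\big).\label{up2}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $r$ is finite. Fix $\eta>0$ and $\mu\in\cK$. Take $\rho$ from Proposition~\ref{local}, and then $\cU$ from Lemma~\ref{mis}. Shrink $\cU$ so that $\int\varphi\,d\nu<\int\varphi\,d\mu+\eta$ for $\nu\in\cU$. Since $S_n\varphi(x)=n\int\varphi\,d\omega_x$, for large $n$ we have
\[
\sum_{x\in\Fix(f^n),\ \omega_x\in\cU}w_\sigma(L_{x,n})^te^{S_n\varphi(x)}\le Ce^{n(P_\mu(\varphi)+3\eta)}.
\]
Finitely many such neighborhoods cover $\cK$, and~\eqref{up1} follows.

For~\eqref{up2}, first choose $\sigma$ and $\psi$ for the measure $\mu$ by Lemma~\ref{thouless}, and then argue as above. Shrink $\cU$ further so that $\int\psi\,d\nu<\lambda^+(\mu)+\eta$ on $\cU$. By \eqref{wJ} and \eqref{dets},
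\begin{equation}\label{Dw}
\Delta_n(x)\le w_\sigma(L_{x,n})\,e^{C+n(\lambda^+(\mu)+\eta)}\qquad\text{if }\omega_x\in\cU.
\end{equation}
We conclude again by compactness.
\end{proof}

If $r=\infty$ we may let $t\to0$ in~\eqref{up2}. For every $\gamma>0$ and every closed $\cK$ this gives
\begin{equation}\label{up3}
\limsup_{n\to\infty}\frac1n\log\sum_{x\in\NFix(f^n,\gamma),\ \omega_x\in\cK}e^{S_n\varphi(x)}\le\sup_{\mu\in\cK}P_\mu(\varphi).
\end{equation}

Following~\cite{Bu20}, we define the \emph{local growth rate} of a sequence of sets $E_n\subset\Fix(f^n)$ as
\[
\lim_{\rho\to0}\limsup_{n\to\infty}\frac1n\log\sup_{z\in\Lambda}\card\{x\in E_n\colon\dist_n(x,z)\le\rho\}.
\]

\begin{corollary}\label{localgrowth}
For every $\gamma\in\bR$ the local growth rate of $\NFix(f^n,\gamma)$ is at most $(\lmax+\gamma)/(r-1)$. For every $\alpha>0$ that of $\HFix(f^n,\alpha)$ is at most $\lmax/(r-1)$. In particular, for a $C^\infty$ map neither rate is positive.
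\end{corollary}

\begin{proof}
Cover $\cM$ by finitely many neighborhoods as in~\eqref{Dw}. Since $w_\sigma$ does not decrease as $\sigma$ decreases, for small $\sigma$ we get
\begin{equation}\label{Dw2}
\Delta_n(x)\le w_\sigma(L_{x,n})\,e^{C+n(\lmax+\eta)}\qquad\text{for all }x\in\Fix(f^n).
\end{equation}
By Proposition~\ref{local}(a), the first rate is at most $t(\lmax+\gamma+\eta)+\eta$. Let $\eta\to0$ and $t\to1/(r-1)$. The second bound follows from~\eqref{hypdet} on letting $\gamma\downarrow0$.
\end{proof}

\subsection{Lower bounds}
The next result is an instance of Katok's method~\cite{Kat} and is essentially known; compare~\cite[Proposition~3]{GW} and~\cite{Gel}. We include a proof because we allow zero entropy and arbitrary critical sets, and because we need all periods in an arithmetic progression.

\begin{proposition}\label{lower}
Let $\Lambda$ be locally maximal, let $\mu\in\cM_{\rm E}$, and let $0<\alpha<\chi(\mu)$. There is $p_0\in\bN$ such that for all $\varphi\in C(\Lambda,\bR)$ and $t\ge0$,
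\[
\lim_{\ell\to\infty}\liminf_{n\to\infty,\ p_0\mid n}\frac1n\log\sum_{x\in\EFix(f^n,\alpha,\ell)}\Delta_n(x)^te^{S_n\varphi(x)}\ge P_\mu(\varphi)+t\lambda^+(\mu).
\]
\end{proposition}

\begin{proof}
Let $(\hat f,\hat\mu)$ be the natural extension. Its points are the sequences $\hat x=(x_k)_{k\ge0}$ with $f(x_{k+1})=x_k$. Since $\int\log\lvert\det df\rvert\,d\mu=\lambda^+(\mu)$ is finite, $\log\lVert df^{-1}\rVert$ is integrable. Fix $\alpha<\alpha_1<\alpha_2<\chi(\mu)$. By the Oseledets theorem, the series
\[
\lVert v\rVert_{\hat x}=\sum_{k\ge0}e^{k\alpha_2}\lvert df^k(x_k)^{-1}v\rvert,\qquad c(\hat x)=\sum_{k\ge0}e^{k\alpha_2}\lVert df^k(x_k)^{-1}\rVert
\]
converge almost everywhere. We have $\lvert v\rvert\le\lVert v\rVert_{\hat x}\le c(\hat x)\lvert v\rvert$, and $df^{-1}$ contracts these norms by $e^{-\alpha_2}$. Moreover,
\[
c(\hat x)\le\big(1+e^{\alpha_2}\lVert df(x_1)^{-1}\rVert\big)\,c(\hat f^{-1}\hat x).
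\]
Put $c_k=c(\hat f^{-k}\hat x)$. By Birkhoff's theorem $\frac1k\log c_k$ has a limit almost everywhere, and by recurrence this limit is $0$.

Let $\phi_k$ be the local inverse of $f$ which sends $x_k$ to $x_{k+1}$, written in exponential charts. By the inverse function theorem there is a constant $b$ such that $\phi_k$ is defined for $\lvert u\rvert\le(2c_k)^{-b}$, with $\lVert d\phi_k(u)-d\phi_k(0)\rVert\le(2c_k)^b\lvert u\rvert^{\beta_0}$. As $c_k$ grows subexponentially, there is $\rho(\hat x)>0$ such that each $\phi_k$ is defined on the ball $\lVert u\rVert_{\hat f^{-k}\hat x}\le\rho(\hat x)e^{-k\alpha_1}$ and contracts the new norms there by $e^{-\alpha_1}$. The oscillations of $\log\lvert\det d\phi_k\rvert$ on these balls are summable in $k$.

Composing the $\phi_k$, we find a set $Y$ of positive measure and constants $\rho,C$ with the following property. For $\hat x\in Y$ and $k\ge0$ there is an inverse branch $g_{\hat x,k}$ of $f^k$ on $B(x_0,4\rho)$ such that
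\begin{equation}\label{branch}
g_{\hat x,k}(x_0)=x_k,\qquad f\circ g_{\hat x,k+1}=g_{\hat x,k},\qquad\lVert dg_{\hat x,k}\rVert\le Ce^{-k\alpha_1},
\end{equation}
and $\log\lvert\det dg_{\hat x,k}\rvert$ oscillates by at most $C$. Shrinking $\rho$ and then $Y$, we may assume that all images lie in $U$, that $x_0\in B(z,\rho)$ for a fixed point $z$, and that $B=\overline B(z,2\rho)$ is convex.

Call $g=g_{\hat x,m}|B$ a \emph{loop of length $m$} if $\hat x\in Y\cap\hat f^mY$ and $Ce^{-m\alpha_1}\le\min\{\frac13,e^{-m\alpha}\}$. A loop is a contraction of $B$ into itself. Two loops of the same length agree on an open and closed subset of $B$, so they either coincide or have disjoint images. By ergodicity, $\hat\mu(Y\cap\hat f^mY)>\hat\mu(Y)^2/2$ for infinitely many $m$. Fix one loop $g_0$ and let $p_0$ be its length.

Let $\eta>0$ and $\Phi=\varphi+t\log\lvert\det df\rvert$. By Katok's entropy formula~\cite[Theorem~1.1]{Kat} there is $\delta>0$ such that, for large $m$, every set of measure at least $\hat\mu(Y)^2/4$ contains $e^{m(h_\mu(f)-\eta)}$ points which are $(m,\delta)$-separated. For the above values of $m$, Birkhoff's theorem lets us apply this to the set of points $x_m$ with $\hat x\in Y\cap\hat f^mY$ and $S_m\Phi(x_m)\ge m(\int\Phi\,d\mu-\eta)$.

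By~\eqref{branch}, the image of one loop contains a number of these separated points which is bounded independently of $m$. Also, $S_m\Phi$ oscillates by $o(m)$ on this image. So for some $m$ there is a finite family $\mathcal G$ of at least $e^{m(h_\mu(f)-2\eta)}$ loops of length $m$, on whose images $S_m\Phi\ge m(\int\Phi\,d\mu-2\eta)$.

Write a multiple $n$ of $p_0$ as $jm+ip_0$ with $0\le i<m$. The maps $g_1\circ\dots\circ g_j\circ g_0^i$ with $g_1,\dots,g_j\in\mathcal G$ have distinct fixed points. These are fixed by $f^n$, and their orbits lie in $U$, hence in $\Lambda$. Only finitely many loops are used, and each contracts at rate $\alpha$ over its full length. So all these points lie in $\EFix(f^n,\alpha,\ell)$ for some $\ell$ independent of $n$. By~\eqref{hypdet}, their contribution to the sum is at least a constant times $\exp\big(n(h_\mu(f)+\int\Phi\,d\mu-4\eta)\big)$.
\end{proof}

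\subsection{The pressure formulas}
We can now prove our main result.

\begin{theorem}\label{main}
Let $f\colon M\to M$ be a $C^r$ map with $1<r\le\infty$, and let $\Lambda$ be a compact locally maximal invariant set. Let $\varphi\in C(\Lambda,\bR)$ and $\alpha\ge0$ satisfy
\begin{equation}\label{H}
\Ptop(\varphi)=\sup\{P_\mu(\varphi)\colon\mu\in\cM_{\rm E},\ \chi(\mu)>\alpha\}.
\end{equation}
\begin{itemize}
\item[(a)] If $\alpha>0$, then \eqref{intro2} holds. In particular, if $f$ is $C^\infty$, then
\[
\Ptop(\varphi)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in\EFix(f^n,\alpha)}e^{S_n\varphi(x)}.
\]
\item[(b)] If $f$ is $C^\infty$, then for every $\gamma>0$
\[
\Ptop(\varphi)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in\NFix(f^n,\gamma)}e^{S_n\varphi(x)},
\]
and the sum may be restricted to expanding points.
\item[(c)] For every $t>1/(r-1)$,
\[
\Ptop(\varphi)=\lim_{\sigma\to0}\limsup_{n\to\infty}\frac1n\log\sum_{x\in\EFix(f^n,\alpha)}w_\sigma(L_{x,n})^te^{S_n\varphi(x)},
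\]
and the sum may be extended to all of $\Fix(f^n)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\mu$ be as in~\eqref{H}, and let $\alpha<\alpha'<\chi(\mu)$. For fixed $\ell$, small $\sigma$ and large $n$, each of the sums contains the points of $\EFix(f^n,\alpha',\ell)$ with weight $e^{S_n\varphi(x)}$, by \eqref{hypdet} and~\eqref{wone}. Proposition~\ref{lower} with $t=0$ and \eqref{H} now give all the lower bounds.

The upper bounds in (b) and (c) are \eqref{up3} and \eqref{up1} with $\cK=\cM$. In (a) we have $\Delta_n(x)\ge(1-e^{-\alpha})^de^{nd\alpha}$ by~\eqref{hypdet}. So \eqref{up2} bounds the growth rate by $\Ptop(\varphi)+t(\lmax-d\alpha)$, and we let $t\to1/(r-1)$.
\end{proof}

\begin{remark}
(i) The hypotheses of \cite[Theorem~1]{GW} imply~\eqref{H}. The condition $\Ptop(\varphi)>\sup_\mu\int\varphi\,d\mu$ imposed there is not needed. Formula~\eqref{GW} itself follows from (c), \eqref{wone} and Proposition~\ref{lower}.

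(ii) Condition~\eqref{H} is used only for the lower bounds, where some hypothesis is necessary. Indeed, the product of the doubling map and an irrational rotation has no periodic point.

(iii) By Proposition~\ref{lower}, equality holds in~\eqref{intro1} if $\Lambda$ is locally maximal and the supremum there is approached by ergodic measures with $\chi(\mu)>0$.
\end{remark}

The upper bounds apply to periodic points of every index, so they also cover saddles.

\begin{corollary}
Let $f$ be a $C^\infty$ diffeomorphism of a compact manifold $M=\Lambda$, let $\varphi\in C(M,\bR)$, and let $\alpha>0$. Suppose that $\Ptop(\varphi)$ is the supremum of $P_\mu(\varphi)$ over the ergodic measures with no exponent in $[-\alpha,\alpha]$. Then
\[
\Ptop(\varphi)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in\HFix(f^n,\alpha)}e^{S_n\varphi(x)}.
\]
\end{corollary}

\begin{proof}
The upper bound follows from~\eqref{up3}. Let $\mu$ be one of the measures in the statement, and let $\eta>0$ be small. If $\mu$ is periodic, its orbit contributes $P_\mu(\varphi)$ to the growth rate. Otherwise we use Katok's horseshoe theorem (see~\cite{ACW} for arbitrary dimension). It provides a horseshoe of entropy larger than $h_\mu(f)-\eta$, all of whose invariant measures have exponents and $\varphi$-integral within $\eta$ of those of $\mu$. Its periodic points contribute at least $P_\mu(\varphi)-2\eta$.
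\end{proof}

\subsection{Sharpness}
We use the familiar device of small oscillations at a flat homoclinic tangency (compare~\cite{DN,Bu20}). We keep the map monotone, so that its entropy is known exactly.

\begin{example}\label{ex1}
Let $1<r<\infty$ and $d\ge1$. Fix a $C^\infty$ diffeomorphism $\zeta$ of $[0,1]$ which is the identity near the endpoints, with $\zeta(\frac12)=\frac12$ and $\zeta'(\frac12)=2$. Choose $b\ge2$ such that the derivatives of $\zeta^n$ up to order $\lceil r\rceil$ are bounded by $b^n$. Let $a\ge4b$ and
\[
I_n=\Big[\frac12+\frac1n,\ \frac12+\frac1n+\frac1{2n^2}\Big].
\]
Take a $C^\infty$ circle map of degree two whose lift $f_0$ satisfies $0\le f_0'\le a$ and
\[
f_0(x)=ax\ \text{ on }\big[0,\tfrac3{4a}\big],\qquad f_0(x)=1+a^{1-n}x\ \text{ on }I_n\text{ for all large }n.
\]
Such a map exists because the gaps between the $I_n$ shrink only polynomially. To the right of $\frac12$ one can take $f_0(x)=1+xc(x)$, with $c$ nondecreasing and flat at $\frac12$. On the circle, $f_0^n$ is the identity on $I_n$.

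Divide $I_n$ into $N_n=\lfloor(a/2b)^{n/(r-1)}\rfloor$ equal intervals, and let $\xi_n$ act on each of them as an affine copy of $\zeta^n$. Put $f=1+a^{1-n}\xi_n$ on $I_n$ for large $n$, and $f=f_0$ elsewhere. The $C^r$ norm of the $n$th perturbation is at most
\[
Ca^{1-n}b^n(2n^2N_n)^{r-1}\le Ca\,2^{-n}(2n^2)^{r-1},
\]
which is summable. So $f$ is $C^r$, and $0\le f'\le a$. The $N_n$ midpoints are fixed by $f^n$, with multiplier $2^n$.

The map $f^i$ is monotone of degree $2^i$, so an $(n,\delta)$-separated set has at most $1+2^n/\delta$ points. Also, $f$ has the doubling map as a factor. Hence $h_{\rm top}(f)=\log2$.

Let $F=f\times\dots\times f$ on $\Lambda=\mathbb T^d$. Then $h_{\rm top}(F)=d\log2$ and $\lmax=d\log a$. An ergodic lift of Lebesgue measure from the product of doubling maps has maximal entropy. By Ruelle's inequality for its marginals, its exponents are at least $\log2$. Thus $\varphi=0$ satisfies~\eqref{H}, and also the hypotheses of~\cite[Theorem~1]{GW}, for every $0<\alpha<\log2$. On the other hand, $\card\EFix(F^n,\alpha)\ge N_n^d$, and so
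\[
\liminf_{n\to\infty}\frac1n\log\card\EFix(F^n,\alpha)\ge h_{\rm top}(F)+\frac{\lmax}{r-1}-d\Big(\log2+\frac{\log2b}{r-1}\Big).
\]
The last term does not depend on $a$. Letting $a\to\infty$, we see that $\ell$ cannot be deleted from~\eqref{GW} for any finite $r$, and that no smaller coefficient can replace $1/(r-1)$ in~\eqref{intro2}. Our $N_n^d$ points have $\Delta_n\ge1$. So, for any given $0\le t<1/(r-1)$, inequality~\eqref{intro1} fails for large $a$. By~\eqref{Dw2}, Theorem~\ref{main}(c) fails as well.
\end{example}

\begin{example}
Let $0<\gamma_n\to\infty$. In Example~\ref{ex1}, replace $\zeta^n$ by $\mathrm{id}+e^{-n\gamma_n/d}(\zeta-\mathrm{id})$ and take $N_n=\lfloor e^{n\sqrt{\gamma_n}}\rfloor$. The perturbations are now summable in every $C^k$ norm, so $F$ is $C^\infty$. It has at least $N_n^d$ expanding fixed points of $F^n$ with $\Delta_n=e^{-n\gamma_n}$, and $N_n$ grows superexponentially. Thus the cutoff $e^{-\gamma n}$ in Theorem~\ref{main}(b) cannot be replaced by any superexponentially small sequence.
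\end{example}

We do not know whether~\eqref{intro1} holds at the endpoint $t=1/(r-1)$ when $r$ is finite. By continuity in $t$, it does hold there if the sum is restricted to $\NFix(f^n,\gamma)$.

\section{Asymptotic distribution and large deviations}\label{s5}

For $C^\infty$ maps, inequality~\eqref{up3} removes the parameter $\ell$ from the large deviation bound of~\cite[Theorem~7]{GW}. It also gives equidistribution of the full sets $\EFix(f^n,\alpha)$, which \cite[Theorem~4]{GW} considers only for expansive maps.

\begin{theorem}\label{equi}
Let $f\colon M\to M$ be a $C^\infty$ map and let $\Lambda$ be a compact locally maximal invariant set. Suppose that $\varphi\in C(\Lambda,\bR)$ has a unique equilibrium state $\mu$, and let $0<\alpha<\chi(\mu)$. Put
\[
Z_n=\sum_{x\in\EFix(f^n,\alpha)}e^{S_n\varphi(x)},\qquad\nu_n=\frac1{Z_n}\sum_{x\in\EFix(f^n,\alpha)}e^{S_n\varphi(x)}\delta_x.
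\]
There is $p_0\in\bN$ such that, as $n\to\infty$ along the multiples of $p_0$,
\[
\frac1n\log Z_n\to\Ptop(\varphi)\qquad\text{and}\qquad\nu_n\to\mu.
\]
Along the same sequence, $\nu_n\{x\colon\omega_x\notin\cU\}$ tends to $0$ exponentially fast for every open neighborhood $\cU$ of $\mu$. The same holds with $\HFix(f^n,\alpha)$, or with $\NFix(f^n,\gamma)$ for $\gamma>0$, in place of $\EFix(f^n,\alpha)$.
\end{theorem}

\begin{proof}
Being unique, $\mu$ is ergodic. Take $p_0$ from Proposition~\ref{lower}. That proposition and~\eqref{up3} give $\frac1n\log Z_n\to\Ptop(\varphi)$.

The entropy map of a $C^\infty$ map of a compact manifold is upper semi-continuous~\cite{New}. This applies to $f|\Lambda$ even if $M$ is not compact, because $f|\Lambda$ embeds in a $C^\infty$ map of a sphere. Hence the supremum of $P_\nu(\varphi)$ over the compact set $\cK=\cM\setminus\cU$ is smaller than $\Ptop(\varphi)$, and \eqref{up3} gives the exponential decay. Finally $\nu_n=\int\omega_x\,d\nu_n(x)$, so $\nu_n\to\mu$. The proof is the same for the other two families.
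\end{proof}

\section{Symbolic extensions}\label{s6}

In this section $M=\Lambda$ is compact and $r$ is finite. A \emph{symbolic extension} of $f$ is a factor map $\pi$ from a subshift over a finite alphabet onto $(M,f)$. Its entropy function $h^\pi_{\rm ext}(\mu)$ is the supremum of the entropies of the lifts of $\mu$.

Downarowicz and Newhouse~\cite{DN} conjectured that $C^r$ maps have symbolic extensions, with an explicit bound on the entropy. Existence was proved for interval maps in~\cite{DM}, for surface maps in~\cite{Bu12}, for three-dimensional diffeomorphisms in~\cite{BL}, and recently for $C^{1+\varepsilon}$ maps in every dimension by Luo and Yang~\cite{LY}. We claim no novelty for existence, nor for the range $r\le2$ studied in~\cite{LY}. The point of the next theorem is the coefficient $1/(r-1)$ for all $r$ and all $d$. The examples in~\cite{DN} show that it is optimal.

For $\nu\in\cM_{\rm E}$, the \emph{Newhouse local entropy} is
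\[
h^{\rm New}(\nu,\rho)=\lim_{c\to1}\inf_{\nu(F)>c}\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\max_E\card E.
\]
Here $E$ ranges over the $(n,\delta)$-separated subsets of $F$ which lie in a $\dist_n$-ball of radius $\rho$ centered in $F$. We use the following theorem of Downarowicz and Maass~\cite{DM}, in the form given in~\cite[Section~2]{Bu12}. \emph{Let $g\ge0$ be affine and upper semi-continuous on $\cM$. Suppose that for all $\mu\in\cM$ and $\eta>0$ there is $\rho>0$ such that $h^{\rm New}(\nu,\rho)\le g(\mu)-g(\nu)+\eta$ for all ergodic $\nu$ near $\mu$. Then there is a symbolic extension with $h^\pi_{\rm ext}(\mu)=h_\mu(f)+g(\mu)$ for all $\mu$.} It is also shown in~\cite[Section~2]{Bu12} that the affine function $\lambda^+$ is upper semi-continuous.

\begin{theorem}\label{sex}
Every $C^r$ map of a compact manifold, $1<r<\infty$, has a symbolic extension with
\[
h^\pi_{\rm ext}(\mu)=h_\mu(f)+\frac{\lambda^+(\mu)}{r-1}\qquad\text{for all }\mu\in\cM.
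\]
In particular, this extension has topological entropy at most $h_{\rm top}(f)+dR(f)/(r-1)$.
\end{theorem}

\begin{proof}
Let $\mu\in\cM$, $\eta>0$ and $t>1/(r-1)$. Take $\sigma$ and $\psi$ from Lemma~\ref{thouless}, and $\rho$ from Proposition~\ref{local}. Let $\nu$ be ergodic and so close to $\mu$ that $\int\psi\,d\nu<\lambda^+(\mu)+\eta$. For $n\ge2$, formula~\eqref{dets} gives
\[
J_0(R_{x,n})^2\ge\det\big(I+df^{n-1}(x)^*df^{n-1}(x)\big).
\]
By the Oseledets theorem, $\liminf\frac1n\log J_0(R_{x,n})\ge\lambda^+(\nu)$ for $\nu$-almost every $x$. Now use~\eqref{wJ}, Lemma~\ref{thouless} and Birkhoff's theorem. We obtain sets $F$ of measure arbitrarily close to $1$ such that, for all large $n$ and all $x\in F$,
\[
w_\sigma(R_{x,n})\ge\exp\big(-n(\lambda^+(\mu)-\lambda^+(\nu)+2\eta)\big).
\]
Proposition~\ref{local}(b) then gives
\[
h^{\rm New}(\nu,\rho/2)\le t\big(\lambda^+(\mu)-\lambda^+(\nu)+2\eta\big)+\eta.
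\]
The function $\lambda^+$ is bounded, and both $\eta$ and $t-1/(r-1)$ can be taken arbitrarily small. So the theorem of Downarowicz and Maass applies with $g=\lambda^+/(r-1)$.
\end{proof}

\end{document}
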